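\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{natbib,parskip,amsmath,amssymb,amsthm,booktabs,bm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\def\vx{{\bm x}}\def\vz{{\bm z}}\def\vw{{\bm w}}\def\vt{{\bm t}}
\def\vb{{\bm b}}\def\ve{{\bm e}}\def\vg{{\bm g}}\def\vc{{\bm c}}
\def\vpsi{{\bm\psi}}\def\vxi{{\bm\xi}}\def\vom{{\bm\omega}}

\title{A Tight Lower Bound for Finding Stationary Points of Lipschitz Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
A line of work begun by \citet{Zhang20} finds a $(\delta,\eps)$-Goldstein stationary point of any Lipschitz function with $O(\delta^{-1}\eps^{-3})$ evaluations of the function and its gradient. A matching lower bound was known only for noisy gradients, and it remained open whether exact evaluations allow a better rate. We prove that every randomized algorithm needs $\Omega(\eps^{-3}\min\{\delta^{-1},\exp(\Omega(\eps^{-2}))\})$ exact evaluations, already in dimension $\mathrm{poly}(1/\eps)$. The known rate is therefore optimal unless $\delta$ is exponentially small in $\eps^{-2}$. This exception is necessary: we give an algorithm that uses $o(\delta^{-1}\eps^{-3})$ evaluations whenever $\log(1/\delta)=\omega(\eps^{-2})$.
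\end{abstract}

\section{Introduction}

Many objectives in machine learning, including the training loss of a ReLU network, are neither smooth nor convex. For such functions no efficient algorithm can guarantee a point with a small gradient. The standard substitute, based on a definition of \citet{Goldstein77}, is a {\em $(\delta,\eps)$-stationary point}: a point at which some convex combination of the gradients within distance $\delta$ has norm at most $\eps$.

\citet{Zhang20} showed that such a point can be found with $\widetilde O(\delta^{-1}\eps^{-3})$ queries in any dimension. Later work obtained this rate with an ordinary gradient oracle \citep{Davis22,Tian22}, and then with stochastic gradients \citep{Cutkosky23}. This left an unusual situation. In smooth optimization, exact gradients are polynomially more powerful than noisy ones. For Lipschitz functions, no dimension-free algorithm gained anything from exactness, yet the lower bounds for exact oracles were far below the upper bound. Table~\ref{tab:bounds} lists the bounds known to us.

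\begin{table}[htp]
\centering\small
\begin{tabular}{@{}llll@{}}
\bf Oracle & \bf Queries & \bf Range & \bf Reference\\ \toprule
Exact or noisy & $O(\delta^{-1}\eps^{-3})$ & & \citet{Zhang20,Cutkosky23}\\ \midrule
Noisy & $\Omega(\delta^{-1}\eps^{-3})$ & $\delta=\Omega(\eps)$ & \citet{Cutkosky23}\\
Exact & $\Omega(\delta^{-1}\eps^{-1})$ & $\delta=\Omega(\eps)$ & via \citet{Carmon20}\\
Exact & $\Omega(\eps^{-2}+\log\delta^{-1})$ & & \citet{Kornowski22}\\ \midrule
Exact & $\Omega(\delta^{-1}\eps^{-3})$ & $\log\delta^{-1}\le c\,\eps^{-2}$ & Theorem~\ref{th:main}\\
Exact & $o(\delta^{-1}\eps^{-3})$ & $\log\delta^{-1}=\omega(\eps^{-2})$ & Theorem~\ref{th:upper}\\ \bottomrule
\end{tabular}
\caption{Bounds for randomized algorithms that find a $(\delta,\eps)$-stationary point of a $1$-Lipschitz function with initial suboptimality at most $1$. Here $c>0$ is an absolute constant.}\label{tab:bounds}
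\end{table}

We close this gap.

\begin{theorem}[Main theorem, informal]
If $\delta\ge\exp(-c\eps^{-2})$, then finding a $(\delta,\eps)$-stationary point from exact values and gradients takes $\Theta(\delta^{-1}\eps^{-3})$ queries. The lower bound holds in a dimension that is polynomial in $1/\eps$ and independent of $\delta$.
\end{theorem}

Thus exact values and gradients are worth only a constant factor in this range. Taking $\delta=\exp(-c\eps^{-2})$ also rules out algorithms with $\mathrm{poly}(d,1/\eps,\log(1/\delta))$ queries in dimension $d$. The proof adapts the embedding that \citet{Daskalakis24} used to bound swap regret in extensive-form games.

\section{Preliminaries}

\paragraph{Stationary points.}
All norms are Euclidean, and $(s)_+=\max\{s,0\}$. Let $\mathcal F_d$ be the set of $1$-Lipschitz functions $f:\R^d\to\R$ with $f(\bm0)-\inf f\le1$. A point $\vx$ is {\em $(\delta,\eps)$-stationary} if the convex hull of the Clarke subgradients of $f$ at points within distance $\delta$ of $\vx$ contains a vector of norm at most $\eps$. For smooth $f$, we can refute this by finding a direction $\vw$ with $\ip{\nabla f(\vx'),\vw}<-\eps\norm\vw$ whenever $\norm{\vx'-\vx}\le\delta$. For Lipschitz constant $L$ and suboptimality $\Delta$, rescaling replaces $(\delta,\eps)$ by $(\delta L/\Delta,\eps/L)$, and the rate becomes $\Delta L^2/(\delta\eps^3)$.

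\paragraph{Oracles.}
An algorithm chooses each query, and its output, as a measurable function of its random coins and the earlier answers. The {\em exact oracle} answers $\vx$ with $(f(\vx),\nabla f(\vx))$. At a point of nondifferentiability it may return any Clarke subgradient. Our hard functions are $C^\infty$, so this convention will not matter.

A {\em noise rule} is a Borel map $\Xi$ with finitely many values, where each value $\Xi(\vx)\subset\R^d$ is a nonempty finite set that is symmetric about the origin. The {\em noisy oracle} for $(f,\Xi)$ answers $\vx$ with $(f(\vx),\nabla f(\vx)+\vxi)$, where $\vxi$ is a fresh uniform sample from $\Xi(\vx)$.

\paragraph{Concentration.}
Let $\vpsi$ be uniform on $\{\pm1/\sqrt k\}^k$ or on the unit sphere of $\R^k$. For any fixed $\ve$ with $\norm\ve\le1$,
\begin{equation}\label{eq:conc}
\Pr\big[|\ip{\vpsi,\ve}|>\eta\big]\le2e^{-k\eta^2/2}.
\end{equation}
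The two cases are Hoeffding's inequality and Lemma 2.2 of \citet{Ball97}.

\section{Previous Bounds for Stationary Points}

\subsection{Upper bounds}

The basic tool is a randomized descent step. It was introduced by \citet{Zhang20}, and we use the following version.

\begin{theorem}[\citealp{Davis22}]\label{th:step}
Let $f$ be $1$-Lipschitz. There is a procedure that, given $\vx$, makes $O(\eps^{-2})$ queries in expectation and either correctly reports that $\vx$ is $(\delta,\eps)$-stationary, or returns $\vx'$ with $\norm{\vx'-\vx}\le\delta$ and $f(\vx')\le f(\vx)-\delta\eps/4$.\footnote{They show that $O(\eps^{-2}\log(1/p))$ queries suffice with probability $1-p$, which gives the bound on the expectation.}
\end{theorem}

Repeating the step gives the rate $O(\delta^{-1}\eps^{-3})$. Randomization is needed for any dimension-free rate \citep{Jordan23}.

\subsection{Lower bounds}

The usual method hides a chain of directions by a random rotation, so that they must be discovered one at a time \citep{Woodworth16,Carmon20}. \citet{Arjevani23} slow each discovery by adding noise to the newest coordinate. \citet{Cutkosky23} deduce their lower bound from that construction.

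Two obstacles prevent us from using it. First, an exact oracle has no noise. Second, these chains have length $\Theta(1/\delta\eps)$ and Lipschitz constant $\Theta(\sqrt{\eps/\delta})$, so they leave $\mathcal F_d$ when $\delta\ll\eps$. They also need at least one dimension per link.

\citet{Daskalakis24} faced a similar shortage of dimensions in online learning. Their hard instance is a tree with exponentially many nodes. They give each level of the tree one row of a matrix, and each node a random sign vector in the row of its level. Until a node is revealed, its vector is nearly orthogonal to everything the learner plays, even over exponentially many rounds. We use this embedding, together with their device of attributing a point to the last hidden object that affects it.

\section{Main Result}

\begin{theorem}[Main theorem]\label{th:main}
There is an absolute constant $c>0$ such that the following holds for all $\delta,\eps\in(0,c]$ and $d\ge\eps^{-18}$. For every randomized algorithm that makes at most
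\[
c\,\eps^{-3}\min\big\{\delta^{-1},\exp(c\eps^{-2})\big\}
\]
queries to the exact oracle, there is a $C^\infty$ function in $\mathcal F_d$ on which its output is $(\delta,\eps)$-stationary with probability less than $1/2$.
\end{theorem}

The construction has three parts. A tree with about $1/\delta$ nodes forces the algorithm to solve its leaves in order. Its internal nodes record progress at every scale, which keeps the function Lipschitz. Each leaf holds a chain of about $1/\eps$ hidden directions, and gradient noise makes each direction cost about $1/\eps^2$ queries. Finally, we replace the noise by a fixed oscillation of tiny amplitude, so that the exact oracle behaves like the noisy one.

Throughout, $r>0$ is a sufficiently small absolute constant, and $O(r)$ hides only absolute constants. Let $M$ be a multiple of $8$ that is sufficiently large in terms of $r$, and let $1\le h\le M^2$ be an integer. Set
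\[
n=2^h,\qquad q=5M,\qquad D=M^7,\qquad k=M^{16}.
\]
We will rescale at the end, with $M=\Theta(1/\eps)$.

\paragraph{The tree.}
We use the tree of \citet{Fenwick94} on the nodes $1,\dots,n$. Let $m_v$ be the largest power of two dividing $v$. The root is $n$, and the parent of $v<n$ is $v+m_v$. The subtree of $v$ is the interval $(v-m_v,v]$, and the leaves are the odd nodes. Given {\em scores} $\tau_v\ge-m_v/2$, define
\begin{equation}\label{eq:tree}
\Gamma_v=\min\Big\{v+\tau_v,\ \min_{w\text{ child of }v}\max\{\Gamma_w,\ w-m_w+2\tau_v\}\Big\}.
\end{equation}
The number $\Gamma_n$ measures progress. A large score at $v$ makes the descendants of $v$ irrelevant, so their coordinates can be reused.

\paragraph{The embedding.}
A point $\vx$ consists of {\em rows} $\vx_a\in\R^k$, indexed by $a\in\{0,\dots,h\}\times\mathbb Z_5$. Any further coordinates are unused. The node $v=(2i+1)2^l$ belongs to the row $a(v)=(l,i\bmod5)$. Independently for each node, we draw the following hidden objects.
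\begin{itemize}
\item An even node $v$ gets a uniform vector $\vpsi_v\in\{\pm1/\sqrt k\}^k$.
\item A leaf $u$ gets a uniformly random system of $q(D+1)$ orthonormal vectors in $\R^k$. We arrange them as the rows of {\em blocks} $B_{u,1},\dots,B_{u,q}\in\R^{(D+1)\times k}$. The first vector of $B_{u,j}$ is called $\vb_{u,j}$.
\end{itemize}
Write $B_{u,j}\vx_{a(u)}=(y_{u,j},\vz_{u,j})\in\R\times\R^D$ and $N(\vz)=\sqrt{r^2+\norm\vz^2}$. The {\em feature vector} $\varphi(\vx)$ consists of the numbers
\[
N_a=N(\vx_a),\qquad s_v=\ip{\vpsi_v,\vx_{a(v)}},\qquad t_{u,j}=y_{u,j}-N(\vz_{u,j}).
\]

\paragraph{The hard function.}
Let $\sigma(t)=\min\{1,(t+4)_+/16\}$. For $\vt\in\R^q$ define the chain
\[
S(\vt)=\sigma(t_1)+\sum_{j=2}^q\min\Big\{\sigma(t_j),\frac{(t_{j-1}-4)_+}4\Big\}-\dist\big(\vt,[-1,\infty)^q\big).
\]
We have $-\norm\vt\le S(\vt)\le q$ and $0\le\partial_jS\le2$. Moreover $\partial_jS=0$ when $t_j>12$. If $-4<t_j<12$, and either $j=1$ or $t_{j-1}>8$, then $\partial_jS\ge1/16$.

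The scores of an even node $v$ and of a leaf $u$ are the following functions of the features:
\begin{equation}\label{eq:scores}
\tau_v=\max\Big\{s_v-\frac{N_{a(v)}}2,\ -\frac{N_{a(v)}}{100}-\frac18,\ -\frac{m_v}2\Big\},\qquad
\tau_u=\max\Big\{\frac{S(\vt_u)-N_{a(u)}/32}M,\ -\frac12\Big\}.
\end{equation}
We call the last entry of each maximum its {\em floor}. For a row $a$ of level $l$, put $R_a=M/10$ if $l=0$ and $R_a=40\cdot2^l$ otherwise. Define
\[
\Phi=-M\min\{\Gamma_n,n\}+\sum_a(N_a-R_a)_+,\qquad f(\vx)=\E_\zeta\,\Phi(\varphi(\vx)+\zeta),
\]
where $\zeta$ has a smooth density supported in the ball of radius $r$. Then $f$ is $C^\infty$, and
\begin{equation}\label{eq:grad}
\nabla f(\vx)=\E_\zeta\big[\varphi'(\vx)^\top\nabla\Phi(\varphi(\vx)+\zeta)\big],
\end{equation}
where $\varphi'$ is the Jacobian. We write $\Gamma_n(\vx)$ and $\tau_v(\vx)$ for the values at $\varphi(\vx)$.

\paragraph{The noise.}
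Order the pairs $(u,j)$ lexicographically, and let $\alpha_{u,j}(\vx)=\E_\zeta\,\frac{\partial\Phi}{\partial t_{u,j}}(\varphi(\vx)+\zeta)$. If all these numbers vanish, set $\Xi(\vx)=\{\bm0\}$. Otherwise take the {\em last} pair with $\alpha_{u,j}(\vx)\ne0$, and let $\Xi(\vx)$ consist of the following vectors, placed in row $a(u)$:
\[
M\,B_{u,j}^\top(0,\vom),\qquad\vom\in\{\pm1/\sqrt D\}^D,\quad|\ip{\vom,\vz_{u,j}}|\le r.
\]
If $\norm{\vx_{a(u)}}>200M$, then $\tau_u$ is at its floor and $\alpha_{u,j}(\vx)=0$. So the selected pair has $\norm{\vz_{u,j}}\le200M$, and by \eqref{eq:conc} at least half of all sign vectors $\vom$ are allowed.

We call a $C^\infty$ function $\tilde f$ a {\em perturbation} of $(f,\Xi)$ if $|\tilde f-f|\le r$ everywhere and, for every $\vx'$,
\begin{equation}\label{eq:pert}
\norm{\nabla\tilde f(\vx')-\nabla f(\vx')-\lambda\vxi}\le r\quad\text{for some }|\lambda|\le1,\ \vxi\in\Xi(\vx''),\ \norm{\vx''-\vx'}\le r.
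\end{equation}

\paragraph{Analysis.}
We first show that only nodes close to the current progress, relative to their own scale, can affect the gradient.

\begin{lemma}\label{lem:tree}
Every node satisfies $\Gamma_v\ge v-m_v+1/2$. At almost every feature vector with $\Gamma_n<n$ there is a node $v$, called {\em active}, such that
\[
|\Gamma_n-v|\le3m_v,\qquad\tau_v\le3m_v,\qquad\nabla\Gamma_n\in\{\nabla\tau_v,2\nabla\tau_v\}.
\]
If $v$ is a leaf, then $\nabla\Gamma_n=\nabla\tau_v$.
\end{lemma}
\begin{proof}
The first claim follows by induction, because $v+\tau_v\ge v-m_v/2$ and every child $w$ has $w-m_w\ge v-m_v$.

Let $p=\Gamma_n<n$. Start at the root and follow entries of \eqref{eq:tree} that attain the minima and maxima. If we pass from $v$ to a child $w$, then $w-m_w+2\tau_v\le p\le v+\tau_v$. Since $v=w+m_w$, eliminating $\tau_v$ gives $p\le w+3m_w$. The descent therefore ends at a node $v$ with $v-m_v<p\le v+3m_v$. There, $p=v+\tau_v$ or $p=w-m_w+2\tau_v$ for a child $w$. In both cases $\tau_v\le3m_v$. The claim about gradients holds because two Lipschitz functions have the same gradient almost everywhere on the set where they agree.
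\end{proof}

The lemma gives $|\alpha_{u,j}|\le2$. It also shows that the first term of $\Phi$ contributes at most $3M$ to the norm of \eqref{eq:grad}. The second term contributes at most $\sqrt{5(h+1)}\le3M$, and noise vectors have norm at most $M$. Since $f(\bm0)\le0$ and $f\ge-Mn$, every perturbation satisfies
\begin{equation}\label{eq:class}
\norm{\nabla\tilde f}\le8M,\qquad\tilde f(\bm0)-\inf\tilde f\le2Mn.
\end{equation}
The next lemma holds for every choice of the hidden objects. It says that there is no stationary point before the end of the tree.

\begin{lemma}\label{lem:descent}
If $\Gamma_n(\vx)\le n-1/2$, then $\vx$ is not $(r,1/3000)$-stationary for any perturbation $\tilde f$.
\end{lemma}
\begin{proof}
Call a node $v$ {\em live} if $|\Gamma_n(\vx)-v|\le4m_v$ and $\tau_v(\vx)\le4m_v$. Distinct nodes in the same row are at least $10m_v$ apart, so each row has at most one live node.

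Call $\varphi(\vx')+\zeta$ {\em nearby} if $\norm{\vx'-\vx}\le2r$ and $\norm\zeta\le r$. Passing from $\varphi(\vx)$ to a nearby vector changes each of $N_a$, $s_v$, $\vt_u$, $\tau_v$ and $\Gamma_n$ by $O(r)$. Hence a node that is active at a nearby vector is live. By the {\em rate} of a function of the features along $\vw$, we mean its derivative at a nearby vector $\varphi(\vx')+\zeta$ in the direction $\varphi'(\vx')\vw$.

For each row $a$ we construct a vector $\vw_a$ in that row, with $\norm{\vw_a}\le2$ and the following properties.
\begin{enumerate}
\item[(a)] If $\norm{\vx_a}\ge R_a-1$, the rate of $N_a$ is at most $-1/3$.
\item[(b)] If the row has a live node $v$, the rate of $\tau_v$ is nonnegative. If also $\norm{\vx_a}\le R_a+1$, it is at least $1/300$ for even $v$, and at least $1/(300M)$ for a leaf.
\item[(c)] $|\ip{\vxi,\vw_a}|=O(r)$ whenever $\vxi\in\Xi(\vx'')$ and $\norm{\vx''-\vx}\le2r$.
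\end{enumerate}
Every nonzero $\vxi$ in (c) comes from a live leaf, so (c) is trivial in all other rows. Write $\hat\vx_a=\vx_a/\norm{\vx_a}$, or $\bm0$ if $\vx_a=\bm0$. If the row has no live node, take $\vw_a=-\hat\vx_a$.

{\em A live even node $v$.} Suppose first that $\norm{\vx_a}\le1/20$ or $\ip{\vpsi_v,\hat\vx_a}\ge5/8$. Then the first entry in \eqref{eq:scores} is the largest at all nearby vectors. Its rate along $\vw_a=\vpsi_v$ is at least $1/2$. Since $\tau_v(\vx)\le4m_v$, we have $\norm{\vx_a}\le33m_v<R_a-1$, so (a) is vacuous.

Otherwise take $\vw_a=\vpsi_v/2-\hat\vx_a$. Here $\nabla N(\vx'_a)=\hat\vx_a+O(r)$, so $N_a$ has rate at most $-1/2+O(r)$. The first entry in \eqref{eq:scores} has rate
\[
1-\tfrac54\ip{\vpsi_v,\hat\vx_a}+O(r)\ge\tfrac15,
\]
and the second has rate at least $1/300$. If $\norm{\vx_a}\le40m_v+1$, the second entry exceeds the floor, because $m_v\ge2$. This proves (a) and (b).

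{\em A live leaf $u$.} We omit the index $u$. If $\norm{\vx_a}\le R_a+1$, then $\norm\vt\le\sqrt2\norm{\vx_a}+r\sqrt q\le M/5$, so $\tau_u$ is above its floor at all nearby vectors.

Suppose first that $\norm{\vx_a}<R_a-1$. If $\dist(\vt,[-1,\infty)^q)\ge1$, let $\bm\nu\ge0$ be the unit vector pointing from $\vt$ to its projection on this orthant, and take $\vw_a=\sum_j\nu_j\vb_j$. The rate of $\vt$ is $\bm\nu$, so the rate of $S$ is at least $1-O(r)$. If the distance is less than $1$, then all $t_j>-2$. Some $t_j$ is at most $10$, since otherwise $S\ge7q/8$ and $\tau_u(\vx)>4$. Take $\vw_a=\vb_j$ for the first such $j$. The rate of $S$ is then at least $1/16$. In both cases the rate of $M\tau_u$ is at least $1/16-1/32$, and $\vw_a$ is orthogonal to the noise.

Now suppose that $\norm{\vx_a}\ge R_a-1$. Put $\vx^*=13\sum_j\vb_j$ and $\vw_a=(\vx^*-\vx_a)/\norm{\vx_a}$. Since $\norm{\vx^*}=O(\sqrt M)$, the rate of $N_a$ is at most $-1/2$. Each $t_j$ is concave in $\vx_a$, so its rate is at least $(13-t_j-O(r))/\norm{\vx_a}$. This is positive whenever $\partial_jS\ne0$ at a nearby vector. Hence $S$ has nonnegative rate, and $M\tau_u$ has rate at least $1/64$ above the floor. Finally, a noise vector is orthogonal to $\vx^*$ and satisfies $|\ip{\vxi,\vx_a}|\le3rM$, which gives (c).

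{\em Combining the rows.} If some row has $\norm{\vx_a}>R_a+1$, take $\vw=\vw_a$. The term $(N_a-R_a)_+$ of $\Phi$ has rate at most $-1/3$, and all other terms have nonpositive rate. Otherwise take
\[
\vw=\sum_{a\text{ of level }0}\vw_a+\frac1M\sum_{a\text{ of level}\,\ge1}\vw_a,\qquad\norm\vw^2\le20+\frac{20h}{M^2}\le40.
\]
Each term $(N_a-R_a)_+$ either vanishes nearby or has nonpositive rate by (a). By (b) and Lemma~\ref{lem:tree}, the term $-M\Gamma_n$ has rate at most $-1/300$.

In either case, \eqref{eq:grad}, \eqref{eq:pert} and (c) give $\ip{\nabla\tilde f(\vx'),\vw}\le-1/300+O(r)\le-1/400$ whenever $\norm{\vx'-\vx}\le r$. Since $\norm\vw\le7$, the lemma follows.
\end{proof}

We next limit what a query reveals. Call $(u,j)$ a {\em stage} if $u$ is a leaf and $j\le M/2$. A point $\vx$ is {\em behind} this stage if both of the following hold.
\begin{enumerate}
\item[(B1)] $\ip{\vpsi_v,\vx_{a(v)}}\le\norm{\vx_{a(v)}}/4$ for every even $v>u$.
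\item[(B2)] If $\norm{\vx_{a(u)}}\le200M$, then $t_{u,j}\le2$, and $\norm{B_{u,i}\vx_{a(u)}}\le1/4$ for all $i>j$.
\end{enumerate}
Let $\Phi^{u,j}$ be obtained from $\Phi$ by substituting $0$ for every $t_{u',j'}$ after $(u,j)$, and $-\infty$ for every $s_v$ with $v>u$.

\begin{lemma}\label{lem:local}
If $\vx$ is behind the stage $(u,j)$, then $\Gamma_n(\vx)\le u+1/2$, and $\Phi=\Phi^{u,j}$ within distance $2r$ of $\varphi(\vx)$.
\end{lemma}
\begin{proof}
Fix a feature vector in this ball. The score $\tau_u$ is at most $1/2$ and is unchanged by the substitution. Indeed, if $\norm{\vx_{a(u)}}>200M$ it is at its floor. Otherwise $t_{u,j}<4$ and $|t_{u,i}|<1$ for $i>j$. The coordinates after $j$ then contribute nothing to $S$, and $S\le j-1/2$.

For even $v>u$, (B1) gives $s_v-N_{a(v)}/2\le-N_{a(v)}/4+O(r)$. Thus $\tau_v<1/4$. If the substitution changes $\tau_v$, then the first entry in \eqref{eq:scores} exceeds the second, which forces $N_{a(v)}\le1$. In that case $v+\tau_v\ge u+3/4$ both before and after the substitution.

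We now climb from $u$ to the root, showing that $\Gamma_w$ is unchanged and at most $u+1/2$ at each node $w$ on the way. This holds for $w=u$. Suppose it holds for $w$, and let $v$ be its parent. Since $\tau_v<1/4$, Lemma~\ref{lem:tree} reduces \eqref{eq:tree} to
\[
\Gamma_v=\min\Big\{v+\tau_v,\ \min_{w'\text{ child of }v}\Gamma_{w'}\Big\}.
\]
A child $w'<w$ involves only nodes before $u$. A child $w'>w$ has $\Gamma_{w'}\ge w+1/2\ge u+1/2$ for any scores. So every entry that changes stays at least $\Gamma_w$, and the claim holds for $v$.
\end{proof}

\begin{lemma}\label{lem:slow}
Let an algorithm make $T=nM^3/256$ queries to the noisy oracle for $(f,\Xi)$. With probability at least $0.9$ over the hidden objects, the noise and its coins, every query satisfies $\Gamma_n(\vx)\le n-1/2$.
\end{lemma}
\begin{proof}
Assign $Q=M^2/64$ consecutive queries to each of the $nM/4$ stages, in order. Consider a modified run in which the answers and the noise rule at stage $(u,j)$ are computed from $\Phi^{u,j}$ in place of $\Phi$. The bounds on $\alpha_{u,j}$ and on the number of allowed sign vectors still apply. By Lemma~\ref{lem:local}, it suffices to show that, with probability $0.9$, every query of this run is behind its stage. On that event the modified run coincides with the real one.

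{\em Later objects.} A query at stage $(u,j)$ is independent of $\vpsi_v$ for $v>u$. By \eqref{eq:conc}, each inequality in (B1) fails with probability at most $2e^{-k/32}$. Given the query and the objects up to $(u,j)$, each vector of a block $B_{u,i}$ with $i>j$ is uniform on the unit sphere of a subspace of dimension at least $k/2$. Applying \eqref{eq:conc} to these $D+1$ vectors gives, for a unit vector $\ve$ determined by the query,
\begin{equation}\label{eq:block}
\Pr\big[\norm{B_{u,i}\ve}>M^{-3}\big]\le2(D+1)e^{-M^3/8}.
\end{equation}
This handles the conditions on $i>j$ in (B2).

{\em The current block.} Condition on the algorithm's coins, the earlier stages and all earlier hidden objects. Then $B=B_{u,j}$ is a uniform orthonormal system in the orthogonal complement $V$ of the earlier blocks of $u$. Let $\vx^s$ be the projection on $V$ of row $a(u)$ of the $s$th query of this stage. Write $B\vx^s=(y_s,\vz_s)$, and let $\alpha_s$ be the value of $\alpha_{u,j}$ at this query. Put
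\[
\vg_s=\alpha_s\big(1,-\nabla N(\vz_s)\big)+M(0,\vom_s)\quad\text{if }\alpha_s\ne0,\qquad\vg_s=\bm0\quad\text{otherwise},
\]
where $\vom_s$ is the sign vector drawn by the oracle. The answer depends on $B$ only through $B\vx^s$ and $B^\top\vg_s$, and the law of $\vg_s$ depends on $B$ only through $B\vx^s$. We reveal $B\vx^s$, $\vg_s$ and $B^\top\vg_s$ after each query.

Let $E_s$ be the span of all $\vx^l$ and $B^\top\vg_l$ with $l<s$. If $\vx^s\notin E_s$, let $\ve_s$ be the normalized component of $\vx^s$ orthogonal to $E_s$. Given the revealed data, the law of $B$ is invariant under orthogonal maps of $V$ that fix $E_s$ pointwise. So $B\ve_s$ has the same law as $B\ve$ for an independent uniform unit vector $\ve$ of $V\cap E_s^\perp$. This space has dimension at least $k/2$. As in \eqref{eq:block}, we may assume that $\norm{B\ve_s}\le M^{-3}$ for all $s$.

Each $\vom_s$ is conditionally uniform on at least half of the sign vectors. By \eqref{eq:conc}, we may also assume that $|\ip{\vom_l,\vom_s}|\le1/(2Q)$ for $l<s$, at a cost of $4e^{-D/(8Q^2)}$ in probability for each pair. Then $\norm{\sum_lc_l\vom_l}\ge\norm\vc/\sqrt2$ for all coefficients $\vc$.

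Now consider a query with $\norm{\vx^s}\le200M$. We can write $\vx^s=\ve+B^\top\sum_lc_l\vg_l$, where $\ve$ lies in the span of the orthonormal vectors $\ve_l$ with $l\le s$, and the sum is over $l<s$ with $\alpha_l\ne0$. We have $\norm{B\ve}\le\sqrt QM^{-3}\norm\ve\le M^{-2}\norm\ve$. The vectors $\ve$ and $\vx^s$ have the same projection on $\ker B$, so $\norm\ve\le2\norm{\vx^s}\le400M$ and $\norm{B\ve}\le1$. Since $|\alpha_l|\le2$ and $\sqrt Q=M/8$,
\[
y_s\le\frac M4\norm\vc+1,\qquad\norm{\vz_s}\ge\Big(\frac M{\sqrt2}-\frac M4\Big)\norm\vc-1.
\]
Hence $t_{u,j}\le y_s-\norm{\vz_s}\le2$, which completes (B2).

Over all stages we have excluded $e^{O(M^2)}$ events, because $n\le2^{M^2}$. Each has probability $e^{-\Omega(M^3)}$, so a union bound finishes the proof.
\end{proof}

It remains to remove the noise. A fine oscillation can change the gradient of a function while barely changing its values, as in the laminates of the calculus of variations \citep{Muller99}. However, an algorithm with exact values might read off the scale of the oscillation and then query below that scale. We prevent this by adding a smooth random function {\em before} choosing the scale.

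\begin{lemma}\label{lem:freeze}
Let $A$ be an algorithm that always makes $T$ distinct queries. There is a $T$-query algorithm $A'$ with the following property. For every $C^\infty$ function $f$ and noise rule $\Xi$, there is a random function $\tilde f$ such that:
\begin{enumerate}
\item $\tilde f$ is a perturbation of $(f,\Xi)$ with probability at least $0.9$;
\item the queries of $A$ to the exact oracle for $\tilde f$, and those of $A'$ to the noisy oracle for $(f,\Xi)$, have laws within total variation distance $0.1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W(\vx)=e^{-\norm\vx^2}p(\vx)$, where $p$ is a polynomial of degree $2T$ with independent centered Gaussian coefficients. Choose their variance so small that, with probability $0.9$, both $|W|$ and $\norm{\nabla W}$ are at most $r/2$ everywhere. For distinct points $\vx^1,\dots,\vx^T$, let $J$ be the vector of values and gradients of $W$ at these points. Its covariance $\Sigma$ is nonsingular. Indeed, the polynomials $\ell(\vx)\prod_{l\ne s}\norm{\vx-\vx^l}^2$ with $\ell$ affine realize any value and gradient at $\vx^s$, and have zero value and gradient at the other points.

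The algorithm $A'$ draws $W$ and runs $A$, adding $(W(\vx),\nabla W(\vx))$ to each answer. Fix $(f,\Xi)$, and call the run of $A'$ on the noisy oracle the {\em ideal run}. We make the following choices in order, based only on the law of this run.
\begin{itemize}
\item By inner regularity, there is a set $K$ that contains all ideal queries with probability $0.99$ and is a finite disjoint union of compact sets, on each of which $\Xi$ is constant.
\item Take a grid of cubes of diameter at most $r$. Make it so fine that $\Xi$ is constant on $K\cap C$ for each cube $C$, and that the ideal queries lie in distinct cubes with probability $0.99$. Shift it so that almost surely no ideal query lies on a face.
\item For each of the finitely many cubes $C$ that meet $K$, take a smooth $\chi_C:\R^d\to[0,1]$ supported inside $C$. Choose these so that, with probability $0.99$, each ideal query in $K$ has a neighborhood on which the corresponding $\chi_C$ equals $1$.
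\item Take a smooth $1$-periodic function $Z$ with $|Z|,|Z'|\le1$, such that $|Z'|=1$ outside a $1/(100T)$ fraction of the period.
\end{itemize}
Independently for each of these cubes, draw $\theta_C$ uniformly from $[0,1]$, and $\vxi_C$ uniformly from the value of $\Xi$ on $K\cap C$. For $\kappa>0$ define
\[
P(\vx)=\kappa\sum_C\chi_C(\vx)\,Z\Big(\frac{\ip{\vxi_C,\vx}}\kappa+\theta_C\Big),\qquad\tilde f=f+W+P.
\]
We have $|P|\le\kappa$, and $\nabla P=\chi_CZ'\vxi_C+\kappa Z\nabla\chi_C$ on $C$. This gives the first property for small $\kappa$.

For the second, consider a {\em hybrid run} in which $A$ receives the values of $f+W$ and the gradients of $\tilde f$. Suppose a query lies in $K$, in a new cube $C$, and $\chi_C=1$ around it. The phase of $Z$ at this query is uniform and independent of $\vxi_C$. So, except with probability $1/(100T)$, we have $\nabla P=\pm\vxi_C$, which by symmetry is a fresh uniform sample from $\Xi$ at the query. For every $\kappa$, the hybrid and ideal runs can therefore be coupled, with the same $W$, so that they agree with probability $0.96$.

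Finally, we compare the hybrid run with the exact run on $\tilde f$. Fix $P$ and the coins of $A$. A sequence of answers then determines the queries. By the chain rule, its density in either run is the Gaussian density with the covariance $\Sigma$ of those queries. The two means differ by a vector $\ve$ listing the values of $P$, so $\norm\ve\le\kappa\sqrt T$. At the answers of the hybrid run, the ratio $\Lambda$ of the exact density to the hybrid density satisfies
\[
|\log\Lambda|=\big|\ve^\top\Sigma^{-1}J-\tfrac12\ve^\top\Sigma^{-1}\ve\big|\le\norm{\Sigma^{-1}}_{\rm op}\big(\kappa\sqrt T\norm J+\kappa^2T\big).
\]
In the ideal run, $\Sigma^{-1}$ and $J$ are almost surely finite and do not depend on $\kappa$. By the coupling and bounded convergence, the distance between the exact and hybrid runs is at most $\E(1-\Lambda)_+\le0.04+o(1)$ as $\kappa\to0$. The distance between the exact and ideal runs is thus at most $0.1$ for small $\kappa$.
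\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $A$ make fewer than $T=nM^3/256$ exact queries. We may assume that it also queries its output and makes exactly $T$ distinct queries, since repeated exact queries give no information. Let $A'$ be the algorithm of Lemma~\ref{lem:freeze}. By Lemma~\ref{lem:slow}, we can fix the hidden objects so that all queries of $A'$ have $\Gamma_n\le n-1/2$ with probability $0.9$.

By Lemma~\ref{lem:freeze}, with probability at least $0.7$ the function $\tilde f$ is a perturbation and all queries of $A$ on $\tilde f$ have $\Gamma_n\le n-1/2$. By Lemma~\ref{lem:descent} and averaging, there is a fixed perturbation $\tilde f$ on which $A$ finds an $(r,1/3000)$-stationary point with probability at most $0.3$.

It remains to set the parameters. Let $M$ be the largest multiple of $8$ with $24000\,\eps M\le1$, and put
\[
h=\min\big\{M^2,\lfloor\log_2(r/\delta)\rfloor\big\},\qquad F(\vx)=\frac{3000\,\eps\delta}r\,\tilde f\Big(\frac{r\vx}\delta\Big).
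\]
By \eqref{eq:class}, $F$ is $1$-Lipschitz and $F(\bm0)-\inf F\le\delta n/(4r)\le1$. It uses $5(h+1)k\le\eps^{-18}$ coordinates. Its $(\delta,\eps)$-stationary points correspond to the $(r,1/3000)$-stationary points of $\tilde f$. The argument above applies to the rescaling of any given algorithm, and
\[
T=\Omega\big(\eps^{-3}\min\{\delta^{-1},\exp(\Omega(\eps^{-2}))\}\big).\qedhere
\]
\end{proof}

\section{A Faster Algorithm for Very Small Radii}

The condition $h\le M^2$ restricts our tight bound to $\log(1/\delta)=O(\eps^{-2})$. We now show that the problem itself changes at this scale.

\begin{theorem}\label{th:upper}
There is an absolute constant $c>0$ and an algorithm that, for all $d$, all $\delta,\eps\in(0,1)$ and all $f\in\mathcal F_d$, finds a $(\delta,\eps)$-stationary point with an expected number of queries at most
\[
O\Big(\delta^{-1}\eps^{-3}\exp\big(-c\,(\eps^2\log(1/\delta))^{1/3}\big)\Big).
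\]
\end{theorem}

The algorithm tries to skip work by extrapolating its last move. If this fails, the descent path must bend, and it cannot bend at too many scales. This kind of multiscale accounting is familiar from the work of \citet{Jones90}.

A {\em $(G,\rho,C)$-step} is a procedure that, from any $\vx$, makes at most $C$ queries in expectation and either finds a $(\delta,\eps)$-stationary point or returns $\vx'$ with $\norm{\vx'-\vx}\le\rho$ and $f(\vx')\le f(\vx)-G$.

\begin{lemma}\label{lem:boost}
Suppose there is a $(G,\rho,C)$-step with $G\le\rho$ and $C\ge8$. For any $\gamma\in(0,1)$ and integer $H\ge64\rho^2/(\gamma G)^2$, there is a $\big((1-\gamma)2^HG,\ 2^H\rho,\ \frac34\,2^HC\big)$-step.
\end{lemma}
\begin{proof}
We define procedures $P_0,\dots,P_H$, all of which stop as soon as a stationary point is found. If a run of $P_j$ from $\vx$ calls the given step $2^jb$ times, its output $\vx^+$ will satisfy
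\begin{equation}\label{eq:gain}
f(\vx)-f(\vx^+)\ge2^jG(1-\gamma+\gamma b).
\end{equation}
The procedure $P_0$ is the given step, with $b=1$. The procedure $P_j$ first runs $P_{j-1}$ from $\vx$, obtaining $\vx'$ and $b'$. If $\vx^+=2\vx'-\vx$ satisfies \eqref{eq:gain} with $b=b'/2$, it returns this point. Otherwise it runs $P_{j-1}$ from $\vx'$, obtaining $\vx''$ and $b''$, and returns $\vx''$. Then $b=(b'+b'')/2$, and \eqref{eq:gain} follows by addition.

Let $e=\norm{\vx^+-\vx}^2/(2^j\rho)^2\le1$, and define $e',e''$ in the same way for the recursive calls. Put $\beta=(\gamma G/2\rho)^2$. When the extrapolation is rejected,
\[
\norm{2\vx'-\vx-\vx''}\ge f(2\vx'-\vx)-f(\vx'')\ge2^{j-1}G\gamma b''.
\]
The parallelogram law then gives $e\le(e'+e'')/2-\beta(b'')^2$. When the extrapolation is accepted, the same inequality holds with the convention $(b'',e'')=(0,1)$. We claim that
\[
e\le1-\beta\big(jb^2/2+b^2-1\big).
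\]
This holds for $j=0$, and for the pair $(0,1)$ at every $j$. For the inductive step, put $\theta=b-b''$. The average of $(b')^2$ and $(b'')^2$ is $b^2+\theta^2$, and $\theta^2+(b'')^2\ge b^2/2$. Substituting these proves the claim.

Since $e\ge0$ and $H\ge16/\beta$, a completed run of $P_H$ has $b^2\le4/(\beta H)\le1/4$. It therefore calls the given step at most $2^{H-1}$ times. The same bound holds for a run that stops early. To see this, let $\bar f$ be the Lipschitz extension of $f$ to $\R^d\times\R$ given by $\bar f(\vx,s)=f(\vx)-s$, and complete the interrupted run using only the steps $(\vx,s)\mapsto(\vx,s+G)$. These have length at most $\rho$ and decrease $\bar f$ by $G$. As $\bar f$ is $\sqrt2$-Lipschitz, the analysis applies with $\beta/2$ in place of $\beta$. It gives $(H/2+1)b^2\le2/\beta+1$, so $b\le0.55$, using $\beta\le1/4$. Thus, up to replacing $1/2$ by $0.55$, the bound holds for every run.

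The extrapolation tests need one new function value each, as the values at the starting points are already known, and there are fewer than $2^H$ tests. Including the first value, the expected cost is at most $2^H(0.55\,C+1)\le\frac34\,2^HC$.\footnote{We assume that a step also returns the value of $f$ at its output. This costs one extra query in Theorem~\ref{th:step}, and the procedures $P_j$ preserve it.}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Theorem~\ref{th:step} gives a $(\delta\eps/4,\delta,O(\eps^{-2}))$-step. Apply Lemma~\ref{lem:boost} $s$ times, with $\gamma=1/(2s)$ and $H=\lceil2^{14}s^2/\eps^2\rceil$. This is allowed because $(1-\gamma)^s\ge1/2$, so $\rho/G\le8/\eps$ throughout. With $K=2^{sH}$, the resulting step decreases $f$ by at least $K\delta\eps/8$ at expected cost $O((3/4)^sK\eps^{-2})$.

Choose the largest $s$ with $K\le1/\delta$, taking $s=0$ and $K=1$ if there is no positive one. Then $s+1=\Omega((\eps^2\log(1/\delta))^{1/3})$. Starting from the origin, a stationary point is found within $9/(K\delta\eps)$ steps. The total expected cost is $O((3/4)^s\delta^{-1}\eps^{-3})$.
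\end{proof}

\section{Conclusion and Future Research}

With exact values and gradients, the randomized complexity of finding a $(\delta,\eps)$-stationary point is $\Theta(\delta^{-1}\eps^{-3})$ whenever $\log(1/\delta)\le c\eps^{-2}$ and $d\ge\eps^{-18}$. The order of this threshold on $\log(1/\delta)$ cannot be improved. Three questions remain.
\begin{enumerate}
\item What is the complexity for fixed $\eps$ as $\delta\to0$? Theorem~\ref{th:upper} shows that it is $o(1/\delta)$, but we do not know whether it is $\delta^{-1+o(1)}$.
\item How small can the dimension be? We have not optimized the exponent $18$. Some growth with $1/\eps$ is needed, because cutting-plane methods are faster in low dimension \citep{Davis22}.
\item How rough must the hard functions be? Ours are $C^\infty$, but the scale of the oscillation in Lemma~\ref{lem:freeze} depends on the algorithm. A quantitative version would show how the complexity depends on a bound on the second derivatives.
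\end{enumerate}

\end{document}
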